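\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Fully coupled FBSDEs and sharp dimension-free estimates\\ for optimal transport maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We prove a sharp comparison theorem for the Brenier map from the standard Gaussian measure. If the potential of the target has a given modulus of convexity, which may take negative values, then the modulus of continuity of the map is bounded by that of a one-dimensional model. In every dimension this gives the optimal Lipschitz constants $2e^{L^2/2}\Phi(L)$ for $L$-log-Lipschitz perturbations of the Gaussian measure and $D/\sqrt{2\pi}$ for log-concave targets of diameter $D$. Questions of Fathi, Mikulincer and Shenfeld and of Kolesnikov are thereby answered in sharp form. We also obtain explicit bounds for log-concave sources, sharp bounds for moment maps, and a dimension-free stability estimate for Brenier maps in the uniform norm. The proofs treat the map as the decoupling field of a fully coupled forward-backward stochastic differential equation (FBSDE) whose forward diffusion coefficient depends on $Z$, and use the monotonicity of the associated algebraic equation.

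\medskip
\noindent{\bf Keywords.} Fully coupled FBSDEs; algebraic equation; Brenier map; contraction theorem; moment map; stability

\section{Introduction}

Brenier~\cite{Br} and McCann~\cite{Mc} showed that an absolutely continuous probability measure $\mu$ on $\R^d$ is carried onto any probability measure $\nu$ by a unique gradient $T$ of a convex function. Caffarelli~\cite{Ca2} proved that $T$ is $1$-Lipschitz when $\mu$ is the standard Gaussian measure $\gamma$ and $\nu=e^{-W}dy$ with $\nabla^2W\ge I$. Since this bound does not depend on $d$, it transfers the isoperimetric, spectral and concentration inequalities of $\gamma$ to $\nu$.

Three lines of work extend this theorem. The first applies the maximum principle to the Monge--Amp\`ere equation. In this way Colombo, Figalli and Jhaveri~\cite{CFJ} treated compactly supported perturbations, and Kolesnikov~\cite{Ko1} obtained a bound of order $\sqrt d\,D$ for the uniform measure on a convex set of diameter $D$. The second uses entropic regularization, see Fathi, Gozlan and Prod'homme~\cite{FGP} and Chewi and Pooladian~\cite{CP}. With it Gozlan and Sylvestre~\cite{GS} proved bounds of the form $|T(x)-T(x')|\le C(L+|x-x'|)$ when $\log(d\nu/d\gamma)$ is $L$-Lipschitz. The third replaces $T$ by the heat flow map of Kim and Milman~\cite{KM}. Dimension-free Lipschitz bounds for that map are due to Mikulincer and Shenfeld~\cite{MS}, Fathi, Mikulincer and Shenfeld~\cite{FMS}, Brigati and Pedrotti~\cite{BP}, and Conforti and Eichinger~\cite{CE}. For log-Lipschitz perturbations the constant in~\cite{BP} is $e^{L^2/2+2L}$.

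Two questions about the Brenier map from $\gamma$ came out of these works. Kolesnikov~\cite{Ko1} asked whether the factor $\sqrt d$ can be removed. Fathi, Mikulincer and Shenfeld~\cite{FMS} asked for a dimension-free Lipschitz bound for log-Lipschitz perturbations. As far as we recall, dimension-free bounds with larger constants, roughly $0.59D$ and $e^{4L^2}$, were announced in 2026 preprints of M.~Gw\'o\'zd\'z. We quote these from memory and do not use them, and we claim no priority for the mere existence of such bounds. Here we find the optimal constants,
\begin{equation}\label{two}
\Lip(T)\le \frac{D}{\sqrt{2\pi}}\qquad\mbox{and}\qquad \Lip(T)\le 2e^{L^2/2}\Phi(L),
\end{equation}
where $\Phi$ is the standard normal distribution function. No other choice of transport map can improve them. Both are special cases of one comparison theorem.

Our method comes from the work of Li and Wei~\cite{LW} on controlled fully coupled FBSDEs. When the forward diffusion coefficient $\sigma$ depends on $z$, their Hamilton--Jacobi--Bellman equation carries an algebraic equation $z=\nabla\varphi\,\sigma(z)$, as in Wu and Yu~\cite{WY}. They solve it because $\varphi$ is monotone and $\sigma$ is dissipative in $z$. The same dissipativity, which is part of the condition of Peng and Wu~\cite{PW}, gives the second order term a sign in It\^o's formula for $\ip{X^1-X^2}{Y^1-Y^2}$, and makes the value function monotone. We observe that the Brenier map from $e^{-V}dx$ to $e^{-W}dy$ is a decoupling field of
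\begin{equation}\label{fbsde}
\left\{\begin{array}{l}
dX_s=-\nabla W(Y_s)\,ds+\sigma(Z_s)\,dB_s,\qquad \sigma(z)=2(z^{-1})^\top,\\
dY_s=-\nabla V(X_s)\,ds+Z_s\,dB_s,
\end{array}\right.
\end{equation}
whose algebraic equation is $z=\nabla T(x)\sigma(z)$. This equation determines $z$ up to an orthogonal matrix, which we use as a control. We choose the control so that $\sigma$ is dissipative in $d-1$ directions and the noise is reflected in the remaining one. What is left is a one-dimensional inequality.

The other ingredients have their own history. The diffusion in (\ref{fbsde}) is that of the Hessian metric studied by Kolesnikov~\cite{Ko2}, also known as the mirror Langevin diffusion~\cite{ZPFP}. The form $\ip{x-x'}{y-y'}$ is the pseudo-Euclidean metric of Kim, McCann and Warren~\cite{KMW}. Coupling by reflection goes back to Lindvall and Rogers~\cite{LR}, and Conforti~\cite{Co} applied it to Schr\"odinger potentials. Moduli of convexity and two-point comparison with a one-dimensional model are taken from Andrews and Clutterbuck~\cite{AC}.

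We now describe the results. Let $\nu=e^{-W}dy$ live on a convex set of diameter at most $2\ell\le\infty$, and suppose that
\begin{equation}\label{mod}
\Big\langle\nabla W(y)-\nabla W(y'),\frac{y-y'}{|y-y'|}\Big\rangle\ge 2w\Big(\frac{|y-y'|}2\Big)
\end{equation}
for a convex function $w$. The exact assumptions are in Section 2. Put $W_0(t)=\int_0^tw(s)ds$. We consider three kinds of sources $\mu=e^{-V}dx$.

\medskip
\textbf{Case 1.} $\mu=\gamma$.

\textbf{Case 2.} $V\in C^{1,1}(\R^d)$ and $0\le\nabla^2V\le I$.

\textbf{Case 3.} $\nu$ is centered and $T=\nabla V$, that is, $T$ is the moment map of $\nu$.

\medskip\noindent
Theorem \ref{th1} states that $\Lip(T)\le C_i$ in Case $i$, where
\begin{equation}\label{const}
C_1=\sqrt{\frac2\pi}\int_0^\ell e^{-W_0(t)}dt,\qquad
C_2=\Big(2\int_0^\ell te^{-2W_0(t)}dt\Big)^{1/2},\qquad
C_3=\int_0^\ell te^{-W_0(t)}dt .
\end{equation}
The constants $C_1$ and $C_3$ are optimal for every admissible $w$. In Case 1 we obtain the whole optimal modulus of continuity.

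The method also compares the maps onto two different targets. If $\mu=\gamma$ and $\nabla^2W_1\ge\kappa I$ with $\kappa>0$, Theorem \ref{th2} gives the sharp estimate
\begin{equation}\label{stabintro}
\sup_{x\in\R^d}|T_1(x)-T_2(x)|\le\frac1\kappa\Lip(W_1-W_2).
\end{equation}
Quantitative stability of Brenier maps has mostly been studied in $L^2$, see Delalande and M\'erigot~\cite{DM}. Khudiakova, Maas and Pedrotti~\cite{KMP} bounded the $\infty$-Wasserstein distance between the targets by the right-hand side of (\ref{stabintro}), and Chewi, Pooladian and Zhang~\cite{CPZ} proved uniform stability of the heat flow map. We know of no earlier dimension-free estimate of this kind for Brenier maps.

Section 2 contains the assumptions and the known results that we use. Section 3 studies (\ref{fbsde}) and its algebraic equation, and derives a two-point inequality (Theorem \ref{twopoint}). The main theorems are proved in Section 4, and Section 5 gives examples, among them (\ref{two}). The Appendix treats the one-dimensional models and the approximation by smooth data.

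\section{Preliminaries}

For matrices we write $\ip{z}{z'}=\tr(z^\top z')$ and $|z|^2=\ip zz$. The process $B$ is a $d$-dimensional Brownian motion. Throughout, $\mu=e^{-V}dx$ and $\nu=e^{-W}\mathbf 1_K\,dy$ are probability measures, and $T$ is the Brenier map from $\mu$ to $\nu$. We fix $\ell\in(0,\infty]$ and assume the following.

\medskip
\noindent(H1) $w:[0,\ell)\to\R$ is continuous and convex, and $w(0)\le0$. If $\ell=\infty$, then $w$ is positive at some point.

\noindent(H2) $K\subset\R^d$ is open and convex with $\diam K\le2\ell$. The function $W$ is locally Lipschitz on $K$, and (\ref{mod}) holds for all $y\ne y'$ in a subset of $K$ of full Lebesgue measure.

\medskip\noindent
If $\ell<\infty$, then $w$ is bounded below. If $\ell=\infty$, then $w(t)\ge ct$ for some $c>0$ and all large $t$. So the constants (\ref{const}) are finite.

\begin{lemma}\label{exist}
{\rm(i)} There is a gradient $T$ of a convex function with $T_\#\mu=\nu$, and it is unique $\mu$-a.e.

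{\rm(ii)} Suppose that $\nu$ has a finite first moment and is centered. Then there is an essentially continuous convex function $V:\R^d\to\R\cup\{+\infty\}$ with $(\nabla V)_\#(e^{-V}dx)=\nu$, and it is unique up to translation of the variable.
\end{lemma}

Part (i) is proved in~\cite{Br,Mc}, and part (ii) by Cordero-Erausquin and Klartag~\cite{CK}. About essential continuity we only need to know that every finite convex function has this property.

\begin{definition}
The data are \emph{regular} if $\diam K<2\ell$, the boundary of $K$ contains no segment, $W$ is smooth in a neighborhood of $\overline K$, and, in Case 2, $V$ is smooth.
\end{definition}

\begin{lemma}\label{reg}
For regular data, in each of the three cases, $V$ is finite and smooth, and $T$ is a smooth diffeomorphism from $\R^d$ onto $K$.
\end{lemma}

In Cases 1 and 2 this is Caffarelli's regularity theorem~\cite{Ca1}, in the form for unbounded domains given by Cordero-Erausquin and Figalli~\cite{CF}. In Case 3 it is due to Berman and Berndtsson~\cite[Theorem 1.1]{BB}. For regular data we write
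$$S=T^{-1}=\nabla\psi,\qquad M=\nabla S=\nabla^2\psi .$$
Here $\psi$ is smooth and convex on $K$, and $M$ is positive definite.

To Case $i$ we attach the function $H=H_i\in C^2([0,\ell))$ defined by $H(0)=0$ and
$$
\Phi(H_1(t))=\frac12+\frac{\int_0^te^{-W_0}ds}{2\int_0^\ell e^{-W_0}ds},\qquad
H_2'(t)=\frac{e^{-W_0(t)}}{\big(2\int_t^\ell se^{-2W_0}ds\big)^{1/2}},\qquad
H_3'(t)=\frac{e^{-W_0(t)}}{\int_t^\ell se^{-W_0}ds}.
$$
Then $H_i'>0$ and $H_i'(0)=1/C_i$. Differentiating $\log H_i'$ gives
\begin{equation}\label{ode}
\frac{H_i''}{H_i'}=G_i-w,\qquad\mbox{where}\quad G_1=H_1H_1',\quad G_2=t(H_2')^2,\quad G_3=tH_3' .
\end{equation}
We shall work with $h(r)=2H(r/2)$, $0\le r<2\ell$. For this function (\ref{ode}) reads
\begin{equation}\label{odeh}
2w(r/2)+\frac{4h''}{h'}=hh',\quad r(h')^2,\quad rh'\qquad\mbox{in Cases 1, 2, 3, respectively.}
\end{equation}
By Proposition \ref{convex} in the Appendix,
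\begin{equation}\label{hprop}
h''\ge0,\qquad h'\ge 1/C_i,\qquad r/C_i\le h(r)\le rh'(r),\qquad \lim_{r\uparrow2\ell}rh'(r)=\infty .
\end{equation}

\section{A fully coupled FBSDE and its algebraic equation}

In this section the data are regular. We begin with the algebraic equation
\begin{equation}\label{alg}
z=M^{-1}\sigma(z),\qquad \sigma(z)=2(z^{-1})^\top,
\end{equation}
in which $M$ is symmetric positive definite and the unknown $z$ is an invertible $d\times d$ matrix.

\begin{proposition}\label{algprop}
{\rm(i)} The solutions of (\ref{alg}) are the matrices $\sqrt2M^{-1/2}O$ with $O$ orthogonal.

{\rm(ii)} Let $M_1,M_2$ be symmetric positive definite, and let $n$ be a unit vector with $M_1n=M_2n$. Put $a=\ip{M_1n}{n}$. For each $\varepsilon\in\{0,1\}$ there are solutions $z_1,z_2$ of (\ref{alg}), with $M=M_1$ and $M=M_2$ respectively, such that
\begin{equation}\label{diss}
\ip{\sigma(z_1)-\sigma(z_2)}{z_1-z_2}\le8\varepsilon,\qquad |(z_1-z_2)^\top n|^2\ge\frac{8\varepsilon}a .
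\end{equation}
\end{proposition}

\begin{proof}
Equation (\ref{alg}) is equivalent to $z^\top Mz=2I$, which gives (i).

The matrix $M_1^{-1}M_2$ is self-adjoint and positive for the inner product $\ip{M_1\cdot}{\cdot}$, and it fixes $n$. Hence there is a basis $e_1=n/\sqrt a,e_2,\dots,e_d$, orthonormal for this inner product, with $M_2e_j=\lambda_j^2M_1e_j$ and $\lambda_1^2=1$. We take $\lambda_1=1-2\varepsilon$, and $\lambda_j>0$ for $j\ge2$.

Let $z_1$ have the columns $\sqrt2e_j$, and let $z_2$ have the columns $\sqrt2e_j/\lambda_j$. Then $z_i^\top M_iz_i=2I$, so $z_i$ solves (\ref{alg}) and $\sigma(z_i)=M_iz_i$. The $j$-th columns of $\sigma(z_1)-\sigma(z_2)$ and of $z_1-z_2$ are $\sqrt2(1-\lambda_j)M_1e_j$ and $\sqrt2(1-\lambda_j^{-1})e_j$. Therefore
$$\ip{\sigma(z_1)-\sigma(z_2)}{z_1-z_2}=-2\sum_{j=1}^d\frac{(1-\lambda_j)^2}{\lambda_j}.$$
The term $j=1$ equals $8\varepsilon$ and the others are nonpositive. Finally, the first column of $z_1-z_2$ is $\varepsilon\sqrt{8/a}\,n$, which gives the second inequality.
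\end{proof}

Fix $y\in K$ and an orthogonal matrix $O$. Let $Y$ solve the SDE with smooth coefficients
\begin{equation}\label{sde}
dY_s=-\nabla V(S(Y_s))\,ds+Z_s\,dB_s,\qquad Z_s=\sqrt2M(Y_s)^{-1/2}O,\qquad Y_0=y,
\end{equation}
up to its exit time $\tau$ from a ball centered at $y$ with closure in $K$. Put $X_s=S(Y_s)$.

\begin{proposition}\label{fb}
The triple $(X,Y,Z)$ solves (\ref{fbsde}) up to time $\tau$, and $Y_s=T(X_s)$.
\end{proposition}

\begin{proof}
Only the forward equation needs a proof. The change of variables formula gives $\log\det M=V(S)-W$. We differentiate in $y_j$ and use $\partial_jM=\nabla^2S^j$ to get
$$\tr(M^{-1}\nabla^2S^j)=(M\nabla V(S))^j-\partial_jW .$$
Since $ZZ^\top=2M^{-1}$, It\^o's formula shows that the drift of $S(Y)$ is $-\nabla W(Y)$. Its diffusion coefficient is $M(Y)Z=\sigma(Z)$.
\end{proof}

Now consider two sets of regular data $(V_i,W_i,T_i)$, $i=1,2$, with the same $K$. They may coincide. For $y_1,y_2\in K$ we use the notation
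$$x_i=S_i(y_i),\qquad \hat x=x_1-x_2,\qquad \hat y=y_1-y_2,\qquad \rho=|\hat y|,\qquad F(y_1,y_2)=\ip{\hat x}{\hat y},$$
and $n=\hat y/\rho$ when $\rho>0$.

\begin{theorem}\label{twopoint}
Let $y_1\ne y_2$, let $k$ be a $C^2$ function near $\rho$, and put $\Psi(r)=rk(r)$. Suppose that $\Psi'(\rho)\ge0$, that $\Psi''(\rho)\ge0$, and that
$$Q(y,y')=F(y,y')-\Psi(|y-y'|)$$
has a local minimum equal to $0$ at $(y_1,y_2)$. Then, with $k$, $\Psi$ and their derivatives evaluated at $\rho$, we have $k'>0$ and
\begin{equation}\label{key}
\ip{\nabla W_1(y_1)-\nabla W_2(y_2)}{n}\le\Gamma-\frac{4(k'')^+}{k'},
\qquad
\Gamma:=\frac1\rho\ip{\Psi'n-\hat x}{\nabla V_1(x_1)-\nabla V_2(x_2)} .
\end{equation}
\end{theorem}

\begin{proof}
Write $M_i=\nabla S_i(y_i)$. The conditions $Q=0$ and $\nabla Q=0$ at $(y_1,y_2)$ are
\begin{equation}\label{first}
\ip{\hat x}{n}=k,\qquad \hat x+\rho M_1n=\Psi'n=\hat x+\rho M_2n .
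\end{equation}
Hence $M_1n=M_2n$. Since $\Psi'=k+\rho k'$, we also get $a:=\ip{M_1n}{n}=k'$, so that $k'>0$.

Fix $\varepsilon\in\{0,1\}$, and let $z_i=\sqrt2M_i^{-1/2}O_i$ be given by Proposition \ref{algprop}. Let $(X^i,Y^i,Z^i)$ be the solution in Proposition \ref{fb} for the $i$-th data, with initial point $y_i$ and control $O_i$. Both solutions are driven by the same $B$. Let $\tau$ be the exit time of $(Y^1,Y^2)$ from a small neighborhood of $(y_1,y_2)$, on whose closure $Q$ is $C^2$ and nonnegative. Then $E[Q(Y^1_{\tau\wedge\delta},Y^2_{\tau\wedge\delta})]\ge0$ for all $\delta>0$.

We apply It\^o's formula to
$$Q(Y^1,Y^2)=\ip{X^1-X^2}{Y^1-Y^2}-\Psi(|Y^1-Y^2|),$$
take expectations, divide by $\delta$ and let $\delta\downarrow0$. The integrands are bounded and continuous, and $\tau>0$ a.s. With $\hat z=z_1-z_2$ we obtain
\begin{align*}
0\le{}&-\rho\ip{\nabla W_1(y_1)-\nabla W_2(y_2)}{n}+\rho\Gamma+\ip{\sigma(z_1)-\sigma(z_2)}{\hat z}\\
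&-\frac{\Psi''}2|\hat z^\top n|^2-\frac{\Psi'}{2\rho}\big(|\hat z|^2-|\hat z^\top n|^2\big).
\end{align*}
By (\ref{diss}) and the signs of $\Psi'$ and $\Psi''=2k'+\rho k''$, the last three terms add up to at most
$$8\varepsilon-\frac{4\varepsilon\Psi''}{k'}=-\frac{4\varepsilon\rho k''}{k'} .$$
We choose $\varepsilon=1$ if $k''>0$ and $\varepsilon=0$ otherwise.
\end{proof}

\begin{lemma}\label{gamma}
In the situation of Theorem \ref{twopoint} the following hold.

{\rm(i)} If $V_1=V_2=V$ and $\alpha I\le\nabla^2V\le I$ with $\alpha\in[0,1]$, then
$$\Gamma\le\alpha kk'+(1-\alpha)\frac{(\Psi')^2}{4\rho}.$$

{\rm(ii)} In Case 3, $\Gamma=\rho k'$.
\end{lemma}

\begin{proof}
(i) We have $\nabla V(x_1)-\nabla V(x_2)=\alpha\hat x+A\hat x$ with $A$ symmetric and $0\le A\le(1-\alpha)I$. By (\ref{first}),
$$\ip{\Psi'n-\hat x}{\hat x}\le\Psi'k-k^2=\rho kk' .$$
Putting $v=\hat x-\frac12\Psi'n$, we also have
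$$\ip{\Psi'n-\hat x}{A\hat x}=\tfrac14(\Psi')^2\ip{An}{n}-\ip{Av}{v}\le\tfrac14(1-\alpha)(\Psi')^2 .$$

(ii) Here $\nabla V_i(x_i)=y_i$, so $\Gamma=\Psi'-k=\rho k'$.
\end{proof}

\begin{remark}
For $\varepsilon=0$, the first inequality in (\ref{diss}) is the monotonicity of $\sigma$ in $z$ that underlies Lemma 3.3 and Proposition 4.1 of~\cite{LW}. Those results do not apply here directly, since $Y$ is vector valued and $\sigma$ is not Lipschitz. The choice $\varepsilon=1$ produces the term $4k''/k'$, which compensates for the lack of convexity of $W$.
\end{remark}

\section{Lipschitz and stability estimates}

We first show that the extrema to which Theorem \ref{twopoint} will be applied are attained.

\begin{lemma}\label{compact}
Consider two sets of regular data with the same $K$. For all $\eta>0$ and $C\in\R$, the set of $(y_1,y_2)\in K\times K$ with $\rho\ge\eta$ and $F(y_1,y_2)\le C$ is compact.
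\end{lemma}

\begin{proof}
By Lemma \ref{reg} it is enough to show that $x_1$ and $x_2$ are bounded on this set. Suppose that $N_j=|x_1^j|+|x_2^j|\to\infty$ along a sequence in it. After passing to a subsequence, $x_i^j/N_j\to\xi_i$ and $y_i^j\to\bar y_i\in\overline K$, with $|\xi_1|+|\xi_2|=1$ and $\bar y_1\ne\bar y_2$.

For $y\in K$, monotonicity gives $\ip{x_i^j-S_i(y)}{y_i^j-y}\ge0$, and so $\ip{\xi_i}{\bar y_i-y}\ge0$. Thus $\bar y_i$ maximizes $\ip{\xi_i}{\cdot}$ on $\overline K$. On the other hand, $F\le C$ gives
$$\ip{\xi_1}{\bar y_1-\bar y_2}+\ip{\xi_2}{\bar y_2-\bar y_1}\le0 .$$
Both terms are nonnegative, so both vanish. One of the $\xi_i$ is nonzero, and the segment $[\bar y_1,\bar y_2]$ lies in the corresponding supporting hyperplane. This is impossible, since $\partial K$ contains no segment.
\end{proof}

\begin{theorem}\label{th1}
Assume (H1) and (H2).

{\rm(i)} In Case $i$, $i=1,2,3$, the map $T$ has a version defined on $\R^d$ with $\Lip(T)\le C_i$.

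{\rm(ii)} In Case 1, moreover,
$$|T(x)-T(x')|\le2H_1^{-1}\Big(\frac{|x-x'|}2\Big),\qquad x,x'\in\R^d .$$

{\rm(iii)} The probability measure $\nu_0$ proportional to $e^{-W_0(|t|)}dt$ on $(-\ell,\ell)$ satisfies (H2). For this target, equality holds in (i) in Cases 1 and 3, and in (ii) whenever $x'=-x$.
\end{theorem}

\begin{proof}
\emph{First step.} Let the data be regular, and use the notation of Section 3 with two copies of them. We claim that
\begin{equation}\label{claim}
\ip{\hat x}{n}\ge h(\rho)\qquad\mbox{for all }y_1\ne y_2\mbox{ in }K .
\end{equation}
Otherwise there is $\theta\in(0,1)$ with
$$m:=\sup_{y_1\ne y_2}\big(\theta h(\rho)-\ip{\hat x}{n}\big)>0 .$$
We have $\ip{\hat x}{n}\ge0$ by monotonicity, and $h$ is bounded on $[0,\diam K]$. So $m$ is finite. Along a maximizing sequence $F$ is bounded above, and $\rho$ stays away from $0$ because $h(0)=0$. By Lemma \ref{compact}, the supremum is attained at some $(y_1,y_2)$.

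Put $k=\theta h-m$ and $\Psi(r)=rk(r)$. Then $Q\ge0$, with equality at $(y_1,y_2)$. At this point $0\le\ip{\hat x}{n}=k<\theta h$, and (\ref{hprop}) gives
$$0<\Psi'=k+\theta\rho h'\le2\theta\rho h',\qquad \Psi''=\theta(2h'+\rho h'')>0,\qquad \frac{(k'')^+}{k'}=\frac{h''}{h'} .$$
Theorem \ref{twopoint} and (\ref{mod}) now yield
\begin{equation}\label{contra}
2w(\rho/2)+\frac{4h''}{h'}\le\Gamma .
\end{equation}
We apply Lemma \ref{gamma}, with $\alpha=1$ in Case 1 and $\alpha=0$ in Case 2. It shows that $\Gamma$ is at most
$$\theta^2hh',\qquad \theta^2\rho(h')^2,\qquad \theta\rho h'$$
in Cases 1, 2, 3, respectively. Since $\theta<1$, inequality (\ref{contra}) contradicts (\ref{odeh}). This proves (\ref{claim}).

\emph{Second step.} For regular data, (\ref{claim}) implies $h(|T(x)-T(x')|)\le|x-x'|$. In Case 1 this is (ii), and in every case it gives (i) by (\ref{hprop}). Both inequalities are preserved under locally uniform convergence, so Proposition \ref{approx} extends them to general data.

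\emph{Third step.} The potential of $\nu_0$ has derivative $\mathrm{sgn}(t)w(|t|)$ for $t\ne0$. For two points of opposite signs, (\ref{mod}) is the midpoint convexity of $w$. For $0<t'<t$ and $r=t-t'$, (H1) gives
$$w(t)-w(t')\ge w(r)-w(0)\ge2w(r/2)-2w(0)\ge2w(r/2).$$
Two negative points are treated by symmetry. So $\nu_0$ satisfies (H2).

In Cases 1 and 3, $H$ maps $[0,\ell)$ onto $[0,\infty)$ by Proposition \ref{convex}. Let $T_0$ be the odd extension of $H^{-1}$, so that $T_0'(0)=C_i$. In Case 1, $T_0$ carries $\gamma$ onto $\nu_0$ by the definition of $H_1$. In Case 3, let $V'=T_0$. Then $(V(H))'=G_3$, and (\ref{ode}) shows that $e^{-V(H)}H'$ is a constant multiple of $e^{-W_0}$. So $T_0$ is the moment map of $\nu_0$. This proves (iii).
\end{proof}

We turn to two different targets.

\begin{theorem}\label{th2}
Let $\alpha I\le\nabla^2V\le I$ with $\alpha>0$. Let $\nu_i=e^{-W_i}\mathbf 1_K\,dy$, $i=1,2$, be probability measures such that $W_2-W_1$ is $L$-Lipschitz on $K$. Let $T_i$ be the Brenier map from $\mu$ to $\nu_i$.

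{\rm(i)} If $\nu_1$ satisfies (H1) and (H2) with $w\ge0$, then $\sup_{\R^d}|T_1-T_2|\le 2C_2^2L/\alpha$.

{\rm(ii)} If $K$ is open and convex and $W_1-\kappa|y|^2/2$ is convex for some $\kappa>0$, then $\sup_{\R^d}|T_1-T_2|\le L/(\alpha\kappa)$.
\end{theorem}

\begin{proof}
We use the function $h$ of Case 2. In (ii) we take $\ell=\infty$ and $w(t)=\kappa t$, so that $h(r)=\sqrt\kappa\,r$ and $C_2=1/\sqrt\kappa$. Put
$$m_0=2C_2L/\alpha\ \mbox{ in (i)},\qquad m_0=C_2L/\alpha\ \mbox{ in (ii)}.$$
We have to show that $|T_1-T_2|\le C_2m_0$. The measure $\nu_2$ satisfies (H1) and (H2) with $w-L$ in place of $w$. By Theorem \ref{th1} and Proposition \ref{approx}, we may therefore assume that both sets of data are regular. Note that
\begin{equation}\label{cross}
\ip{\nabla W_1(y_1)-\nabla W_2(y_2)}{n}\ge2w(\rho/2)-L .
\end{equation}

\emph{First step.} The function $F$ need no longer be nonnegative, so we bound it from below. The density of $\nu_i$ is bounded below on $K$, and $\int|\nabla\psi_i|^pd\nu_i=\int|x|^pd\mu<\infty$ for every $p\ge1$. By Morrey's inequality, $\psi_i$ extends continuously to $\overline K$. By convexity,
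$$F(y_1,y_2)\ge(\psi_1-\psi_2)(y_1)-(\psi_1-\psi_2)(y_2).$$
Hence $F$ is bounded below, and $\liminf F\ge0$ along every sequence with $\rho\to0$.

\emph{Second step.} Let $m>0$. By (\ref{hprop}), the function $g_m(r)=r(h(r)-m)$ is strictly convex on $[0,2\ell)$. Its minimum point $r_m>0$ is the unique solution of
$$h(r_m)+r_mh'(r_m)=m,$$
and it depends continuously on $m$. We have
\begin{equation}\label{rm}
r_mh'(r_m)\ge m/2,\qquad c_m:=-g_m(r_m)=r_m^2h'(r_m)>0 .
\end{equation}
Put $\Psi_m(r)=g_m(r\vee r_m)=\min_{s\ge r}g_m(s)$. We claim that
\begin{equation}\label{claim2}
F(y_1,y_2)\ge\Psi_m(\rho)\qquad\mbox{for all }y_1,y_2\in K\mbox{ and }m>m_0 .
\end{equation}

The function $m\mapsto\inf_{K\times K}(F-\Psi_m(\rho))$ is continuous. It tends to $+\infty$ as $m\to\infty$, because $\Psi_m(\rho)\le g_m(\diam K)$. So if (\ref{claim2}) fails, this infimum equals $0$ for some $m>m_0$. Along a minimizing sequence $F$ is bounded above, and $\rho$ stays away from $0$ by the first step, since $\Psi_m(0)<0$. By Lemma \ref{compact}, the infimum is attained at some $(y_1,y_2)$ with $\rho>0$.

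Suppose first that $\rho>r_m$. We apply Theorem \ref{twopoint} with $k=h-m$ and $\Psi=g_m$. Here $\Psi''>0$ and $0<\Psi'\le2\rho h'$. Lemma \ref{gamma} and (\ref{hprop}) give
$$\Gamma\le\alpha(h-m)h'+(1-\alpha)\rho(h')^2\le\rho(h')^2-\alpha m/C_2 .$$
Together with (\ref{key}), (\ref{cross}) and (\ref{odeh}), this yields $\alpha m/C_2\le L$, contrary to $m>m_0$.

Suppose next that $\rho\le r_m$. Since $\Psi_m\ge-c_m$ with equality at $\rho$, Theorem \ref{twopoint} applies with $\Psi\equiv-c_m$ and $k(r)=-c_m/r$. Lemma \ref{gamma} gives $\Gamma\le-\alpha c_m^2/\rho^3$, and so
$$L\ge2w(\rho/2)+\alpha c_m^2/\rho^3 .$$
In (i), it follows from $w\ge0$ and (\ref{rm}) that
$$L\ge\alpha r_mh'(r_m)^2\ge\frac{\alpha m}{2C_2}.$$
In (ii), we have $r_m=m/(2\sqrt\kappa)$ and $c_m=\sqrt\kappa\,r_m^2$. As $\alpha\le1$,
$$L\ge\alpha\kappa\Big(\rho+\frac{r_m^4}{\rho^3}\Big)\ge\frac{2\alpha\kappa r_m^2}\rho\ge2\alpha\kappa r_m=\frac{\alpha m}{C_2}.$$
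Both conclusions contradict $m>m_0$. This proves (\ref{claim2}).

\emph{Third step.} Take $y_i=T_i(x)$, so that $F=0$. By (\ref{claim2}), $g_m(\rho\vee r_m)\le0$, and hence
$$\rho/C_2\le h(\rho\vee r_m)\le m .$$
It remains to let $m\downarrow m_0$.
\end{proof}

\begin{remark}
For $\mu=\gamma$, Theorem \ref{th2}(ii) is (\ref{stabintro}). Equality holds when $\nu_1$ and $\nu_2$ are Gaussian with covariance $\kappa^{-1}I$ and different means.
\end{remark}

\begin{remark}
If $0\le\nabla^2V\le\Lambda I$, a dilation of the source gives $\Lip(T)\le\sqrt\Lambda\,C_2$. For $w(t)=\kappa t$ and $\ell=\infty$ this is Caffarelli's constant $\sqrt{\Lambda/\kappa}$. We do not claim that $C_2$ is optimal for other moduli, and our argument needs the convexity of $V$.
\end{remark}

\section{Examples}

We first note that the constants in Case 1 cannot be improved by using other maps. Suppose that a Lipschitz map $\widetilde T$ carries $\gamma$ onto a measure whose first marginal is $\nu_0$. The first coordinate of $\widetilde T$ has median $0$, so the Gaussian isoperimetric inequality gives
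$$\Phi(H_1(t))=\nu_0((-\infty,t])\ge\Phi\big(t/\Lip(\widetilde T)\big),\qquad 0<t<\ell .$$
Letting $t\downarrow0$, we get $\Lip(\widetilde T)\ge C_1$.

\begin{example}[Log-Lipschitz perturbations]
Let $W=U+g$, where $U-|y|^2/2$ is convex and $g$ is $L$-Lipschitz. Then (H1) and (H2) hold with $\ell=\infty$ and $w(t)=t-L$. We find
$$C_1=2e^{L^2/2}\Phi(L),\qquad C_2^2=1+2\sqrt\pi\,Le^{L^2}\Phi(\sqrt2L),\qquad C_3=1+\sqrt{2\pi}\,Le^{L^2/2}\Phi(L).$$
In every dimension, $C_1$ and $C_3$ are attained by the product measure with $W(y)=|y|^2/2-L|y^1|+\mathrm{const}$. This gives the sharp answer to the question of~\cite{FMS}. Since $C_2$ is of order $\sqrt L\,e^{L^2/2}$ for large $L$, the exponential rate is optimal in Case 2 as well.
\end{example}

\begin{example}[Bounded supports]
Let $\diam K\le D<\infty$, and let $W-\kappa|y|^2/2$ be convex, where $\kappa\in\R$ may be negative. With $\ell=D/2$ and $w(t)=\kappa t$, the Brenier map from $\gamma$ satisfies
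$$\Lip(T)\le\frac1{\sqrt{2\pi}}\int_{-D/2}^{D/2}e^{-\kappa t^2/2}dt .$$
For log-concave targets we take $\kappa=0$ and get
$$C_1=\frac D{\sqrt{2\pi}},\qquad C_2=\frac D2,\qquad C_3=\frac{D^2}8 .$$
Uniform measures on thin boxes, whose maps are products, show that $C_1$ and $C_3$ are optimal in every dimension. This gives the sharp answer to the question of~\cite{Ko1}. Also, Theorem \ref{th2}(i) shows that an $L$-log-Lipschitz change of such a target moves the Brenier map from $\gamma$ by at most $LD^2/2$ at each point.

The value of $C_3$ is a sharp operator norm counterpart of Klartag's bound $\Delta V\le2\sup_K|y|^2$ for moment maps~\cite{Kl}. More generally, through Fathi's construction~\cite{Fa}, every centered measure satisfying (H1) and (H2) has a Stein kernel with values between $0$ and $C_3I$.
\end{example}

\begin{example}[Gaussian mixtures]
Let $\nu=\gamma*\pi$, where the probability measure $\pi$ is supported in $\{|\xi|\le R\}$ with $R>0$. Up to a constant, $W=|y|^2/2-J$ with
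$$J(y)=\log\int e^{\ip y\xi-|\xi|^2/2}\pi(d\xi).$$
For a unit vector $n$, the function $u(s)=\ip{\nabla J(y+sn)}{n}$ is the mean of $\ip\xi n$ under a tilt of $\pi$, and $u'$ is the corresponding variance. Hence $0\le u'\le R^2-u^2$. So either $u$ is constant, or $(\operatorname{artanh}(u/R))'\le R$. In both cases
$$u(r)-u(0)\le2R\tanh(Rr/2).$$
Thus (H1) and (H2) hold with $\ell=\infty$ and $w(t)=t-R\tanh(Rt)$. The Brenier map from $\gamma$ satisfies
$$\Lip(T)\le\sqrt{\frac2\pi}\int_0^\infty e^{-t^2/2}\cosh(Rt)\,dt=e^{R^2/2}.$$
Equality holds when $\pi$ is uniform on two antipodal points of the sphere of radius $R$.
\end{example}

\section{Appendix}

We prove here the properties of the one-dimensional models, and the approximation result used in Section 4.

\begin{proposition}\label{convex}
Under (H1), each $H=H_i$ is convex, and $tH'(t)\to\infty$ as $t\uparrow\ell$. In Cases 1 and 3, also $H(t)\to\infty$.
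\end{proposition}

\begin{proof}
The functions $G_1,G_2,G_3$ in (\ref{ode}) are the derivatives of
$$\tfrac12H_1^2,\qquad -\tfrac12\log\int_t^\ell se^{-2W_0}ds,\qquad -\log\int_t^\ell se^{-W_0}ds .$$
So in each case $G=G_i$ satisfies
\begin{equation}\label{div}
\int_0^\ell G(t)\,dt=\infty .
\end{equation}
The function $p=H''/H'=G-w$ is locally absolutely continuous, and $p(0)=-w(0)\ge0$. Let $w'$ denote the right derivative of $w$. Then $p'=q+cp$ a.e., where in the three cases
$$(q,c)=\big((H')^2-w',\,G\big),\qquad\big((H')^2-w',\,2G\big),\qquad\big(H'-w',\,G\big).$$
With $E(t)=\int_0^tc(s)ds$, which is nondecreasing, this means that $(e^{-E}p)'=e^{-E}q$.

Suppose that $p(t_1)<0$, and let $(t_0,t_2)$ be the component of $\{p<0\}$ containing $t_1$. Since $p(t_0)=0$, the function $q$ is negative at some point of $(t_0,t_1)$. On $(t_0,t_2)$, $H'$ is positive and decreasing and $w'$ is nondecreasing, so $q$ is nonincreasing. Hence $q<0$ on $[t_1,t_2)$, and there
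$$p(t)\le e^{E(t)-E(t_1)}p(t_1)\le p(t_1)<0 .$$
It follows that $t_2=\ell$ and that $H'(t)\le H'(t_1)e^{p(t_1)(t-t_1)}$ on $[t_1,\ell)$. This contradicts (\ref{div}). So $H$ is convex.

If $\ell=\infty$, the two limits follow from $H'\ge H'(0)>0$. If $\ell<\infty$, then (\ref{div}) shows that $H'$ is unbounded, and in Cases 1 and 3 that $H$ is unbounded.
\end{proof}

\begin{proposition}\label{approx}
Assume (H1) and (H2). In each case there are regular data $(\mu_j,\nu_j,T_j)$ of the same case, satisfying (H2) with the same $w$ and $\ell$, with the following property. If $\sup_j\Lip(T_j)<\infty$, then a subsequence of $(T_j)$ converges locally uniformly to a version of $T$, up to a translation of the variable in Case 3.

In Cases 1 and 2 the construction preserves a bound $\nabla^2V\ge\alpha I$. For two targets on the same $K$ it can be carried out with common domains and sources, and it does not increase $\Lip(W_2-W_1)$.
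\end{proposition}

\begin{proof}
The function $|y|^2-\log\min\{1,\dist(y,\partial K)\}$ is strictly convex on $K$, and its sublevel sets are compact. Let $K_j$ be the set where it is less than $j$, for large $j$. Then $K_j\uparrow K$, the set $\overline K_j$ is a compact subset of $K$, $\diam K_j<2\ell$, and $\partial K_j$ contains no segment.

Let $W^j$ be a mollification of $W$, defined near $\overline K_j$, with $|W^j-W|\le1/j$ on $K_j$. Inequality (\ref{mod}) is invariant under translations and averages, so it holds for $W^j$. Let $\nu_j$ be the probability measure proportional to $e^{-W^j}\mathbf 1_{K_j}dy$. Then $\nu_j\to\nu$ in total variation. For two targets we use the same mollifier.

\emph{Cases 1 and 2.} Let $\mu_j$ be the probability measure proportional to $e^{-V*\eta_j}dx$, where $\eta_j$ is an even mollifier supported in the ball of radius $1/j$. The Hessian bounds are preserved, and $\mu_j=\gamma$ in Case 1. Since $0\le V*\eta_j-V\le j^{-2}$, we have $\mu_j\to\mu$ in total variation.

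Suppose that the $T_j$ are uniformly Lipschitz. Then $(T_j(0))$ is bounded, because $(\nu_j)$ is tight. So a subsequence of $(T_j)$ converges locally uniformly. The limit is the gradient of a convex function and carries $\mu$ onto $\nu$. By Lemma \ref{exist}(i), it is a version of $T$.

\emph{Case 3.} The barycenter of $\nu_j$ tends to $0$ by dominated convergence, and we translate $\nu_j$ so that it is centered. Since $0\in K$, there is $r>0$ such that the densities of the $\nu_j$ are uniformly bounded below on $\{|y|\le2r\}$ for large $j$. Let $T_j=\nabla V^j$ be the moment map of $\nu_j$, translated so that $T_j(0)=0$. Put $u_j=V^j-V^j(0)$. If the $T_j$ are uniformly Lipschitz, then $0\le u_j\le C|x|^2$.

The Legendre transform $u_j^*$ is convex and nonnegative, and $u_j^*(T_j(x))\le\ip{x}{T_j(x)}$. Integration by parts gives
$$\int u_j^*\,d\nu_j\le\int\ip{x}{\nabla V^j}e^{-V^j}dx=d .$$
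By Jensen's inequality on balls of radius $r$, it follows that $u_j^*\le C'$ on $\{|y|\le r\}$. Hence
$$r|x|-C'\le u_j(x)\le C|x|^2 .$$
In particular $V^j(0)=\log\int e^{-u_j}dx$ is bounded. So a subsequence of $(V^j)$ converges in $C^1_{\rm loc}$ to a finite convex function $\overline V$. By dominated convergence, $\nabla\overline V$ carries $e^{-\overline V}dx$ onto $\nu$. Lemma \ref{exist}(ii) completes the proof.
\end{proof}

\end{document}
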